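\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cross}{Cross}
\DeclareMathOperator{\Type}{Type}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Inf}{Inf}
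\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Bargmann-Fock percolation has exceptional times under the heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solve the heat equation in the plane with a white noise as initial condition. At a fixed time the solution is a rescaled Bargmann-Fock field, and its positive set has only bounded components. We prove that almost surely there are exceptional times, forming a set of positive Hausdorff dimension, at which an unbounded component appears. This dynamics is deterministic: no randomness is added, and the field at one time determines the field at all times.

The proof rests on a dichotomy. Let $f$ be a Bargmann-Fock field and let $g$ be a smooth short-range Gaussian field, jointly stationary and Gaussian with $f$. Then either $g$ is a multiple of a translate of $f$, or the whole nodal topology of $g$ is asymptotically independent of the crossing events of $f$. Quantitatively, a small perturbation that is transverse to translations is as destructive as an independent noise of nearly the same size.
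\end{abstract}

\maketitle

\section{Main results}

\subsection{The heat flow has exceptional times}\label{ss:heat}

Let $W$ be a white noise on $\R^2$ and let
\[
u_t(x)=\frac1{2\pi t}\int_{\R^2}e^{-|x-y|^2/2t}\,dW(y)
\]
be the solution of $\partial_tu=\frac12\Delta u$ started from $W$. Up to a dilation and a constant factor, $u_t$ is the Bargmann-Fock field, the centered Gaussian field with covariance $e^{-|x-y|^2/2}$. Hence, for each fixed $t$, all the components of $\{u_t>0\}$ are a.s.\ bounded \cite{Ale,BG}. The sign of $u_t$ is the Ohta-Jasnow-Kawasaki model of phase ordering \cite{OJK}; see \cite{HLR} for the role of this field in the Allen-Cahn equation.

\begin{theorem}\label{t:heat}
There exists $\gamma>0$ such that, almost surely, the set
\[
\{t>0:\ \{u_t>0\}\text{ has an unbounded component}\}
\]
meets every non-empty open subinterval of $(0,\infty)$ in a set whose Hausdorff dimension belongs to $[\gamma,1-\gamma]$.
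\end{theorem}

Exceptional times are usually produced by fresh randomness. Here there is none. The Fourier transform of the heat kernel does not vanish, so each $u_t$ determines $W$. We show that the \emph{topology} of $\{u_t>0\}$ is nevertheless forgotten at once.

To state this, let $\Lambda_r=[-r,r]^2$ and $D_n=\Lambda_{n^2}$. The \textbf{strata} are the plane, the horizontal and vertical lines through the points of $\Z^2$, and the points of $\Z^2$. Write $\nabla_S$ for the gradient along a stratum $S$. A function $v$ is \textbf{$s$-singular} at $(x,S)$ if
\[
x\in S,\qquad |v(x)|\le s,\qquad |\nabla_Sv(x)|\le s .
\]
The functions that are nowhere $0$-singular form an open subset of $C^2(D_n)$. We denote by $\Type_n(v)$ the connected component of this subset that contains $v$. By the isotopy lemma (see e.g.\ \cite{BMR}), the positive sets of two functions of the same type differ by an isotopy that preserves the strata. In particular, the type determines every connection event in every union of grid squares. One such event is $\Cross(Q)$, that $\{v>0\}$ crosses the rectangle $Q$ from left to right, when $Q$ has its corners in $\Z^2$.

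\begin{theorem}\label{t:heatNS}
There exists $\alpha>0$ with the following property. For every rectangle $Q$ with corners in $\Z^2$ and sides parallel to the axes, there is $C$ such that for all $n$ and all $t\in[1+n^{-\alpha},2]$,
\[
\Var\Big(\P\big[u_1\in\Cross(nQ)\,\big|\,\Type_n(u_t)\big]\Big)\le Cn^{-\alpha}.
\]
\end{theorem}

\subsection{Generalization to other Gaussian perturbations}\label{ss:gen}

From now on $W$ is a white noise on $\R^2\times E$, where $E$ is a $\sigma$-finite measure space with $L^2(E)$ separable. A \textbf{kernel} is a Schwartz function $q:\R^2\to L^2(E)$. We set $q^x(y)=q(x-y)$ and $q\star W(x)=\langle q^x,W\rangle$. The kernel is \textbf{normalized} if $\|q\|=1$ in $L^2(\R^2\times E)$.

We fix a set $\cB$ of kernels that is bounded for every Schwartz seminorm. The kernels $q,q',q_t$ below are normalized elements of $\cB$, and all constants may depend on $\cB$.

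\begin{condition}[Bargmann-Fock kernel]\label{c:BF}
The kernel $q$ is non-negative, and $q\star W$ has covariance $e^{-|x-y|^2/2\lambda^2}$ for some $\lambda>0$.
\end{condition}

Since $\cB$ is bounded, $\lambda$ stays in a compact subset of $(0,\infty)$. For $f=q\star W$ and $g=q'\star W$, define
\[
d(q,q')=\Big(1-\sup_{x\in\R^2}\E[f(0)g(x)]^2\Big)^{1/2}.
\]
This quantity vanishes exactly when $g=\pm f(\cdot+v)$ for some $v\in\R^2$. In that case the type of $g$ gives information on the crossings of $f$, because a crossing of a longer and thinner translated rectangle forces a crossing of $nQ$. The next theorem says that this is the only obstruction. It makes no positivity or symmetry assumption on $q'$, so $g$ may for instance be a multiple of $\Delta f$, or of $f+f(\cdot+v)$ with $v\neq0$.

\begin{theorem}\label{t:dicho}
There exists $\alpha>0$ such that, for every $Q$ as above, there is $C$ with the following property. If $q$ satisfies Condition \ref{c:BF} and $d(q,q')\ge n^{-\alpha}$, then
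\[
\Var\Big(\P\big[f\in\Cross(nQ)\,\big|\,\Type_n(g)\big]\Big)\le Cn^{-\alpha}.
\]
The constant $C$ may depend on $\lambda$.
\end{theorem}

Theorem \ref{t:heat} extends to paths of kernels that move transversally to translations.

\begin{condition}[Non-rigid path]\label{c:path}
The kernels $(q_t)_{t\in I}$ are indexed by a compact interval and satisfy Condition \ref{c:BF}. There are $a,c,C>0$ such that, for all $s\ne t$,
\[
c|t-s|\le d(q_s,q_t)\le C|t-s|^a\qquad\text{and}\qquad \frac{q_t-q_s}{d(q_s,q_t)}\in\cB .
\]
\end{condition}

\begin{theorem}\label{t:exc}
Assume Condition \ref{c:path} and let $f_t(x)$ be the jointly continuous version of $q_t\star W(x)$. Let $\cE$ be the set of $t\in I$ for which $\{f_t>0\}$ has an unbounded component. Then almost surely $\gamma\le\dim_H\cE\le1-\gamma$, where $\gamma>0$ depends only on $a$.
\end{theorem}

For the heat flow, $E$ is a point and $q_t(x)=(\pi t)^{-1/2}e^{-|x|^2/2t}$. One computes
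\[
d(q_s,q_t)=\frac{|t-s|}{t+s}.
\]
So Condition \ref{c:path} holds on every compact subinterval of $(0,\infty)$. Theorems \ref{t:heat} and \ref{t:heatNS} therefore follow from Theorems \ref{t:exc} and \ref{t:dicho}.

The two random dynamics of Garban and Vanneuville \cite{GV} are also covered. Take $E=\R$ and $q_t(x,e)=(2/\pi)^{1/2}e^{-|x|^2}k(e-t)$. The choice $k(r)=\sqrt2\exp(r)\1_{r\le0}$ gives the Ornstein-Uhlenbeck dynamics. The choice $k(r)=(2/\pi)^{1/4}\exp(-r^2)$ gives the horizontal sections of the Bargmann-Fock field in $\R^3$.

\subsection{Random versus deterministic dynamics}

Dynamical percolation was introduced in \cite{HPS} and noise sensitivity in \cite{BKS}. Exceptional times were constructed by Schramm and Steif \cite{SS} on the triangular lattice, and by Garban, Pete and Schramm \cite{GPS} on $\Z^2$. Tassion and Vanneuville \cite{TV} gave another approach, through differential inequalities. Conservative dynamics were studied in \cite{BGS,GVex}. All these dynamics are driven by independent clocks.

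The closest earlier work is \cite{GV}. It proves that Bargmann-Fock crossings are sensitive to a polynomially small Ornstein-Uhlenbeck noise, and it conjectures that exceptional times exist for the two random dynamics above (see also \cite{DRRV}). For both of them $f_t$ is a multiple of $f_0$ plus an independent copy, so each Wiener chaos is contracted by an explicit factor. For the heat flow the conditional expectation given $u_s$ is the identity, and nothing is contracted. In \cite[Section 3]{GV} it is observed that, in Fourier terms, it is unclear why a vertical translation decorrelates crossings while a horizontal one does not. Theorem \ref{t:dicho} shows that horizontal translations are the only exception.

\subsection{The main tool: a comparison with independent noise}

Call a measurable map $\Phi:C(D_n)\to[0,1]$ \textbf{topological} if it is constant on each type. With $f'$ an independent copy of $f$, put
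\[
V_\Phi(\sigma)=\Var\Big(\E\big[\Phi(\sqrt{1-\sigma^2}f+\sigma f')\,\big|\,f\big]\Big).
\]
This is a non-increasing function of $\sigma\in[0,1]$. It equals the covariance of $\Phi$ between times $0$ and $t$ of the Ornstein-Uhlenbeck dynamics, where $e^{-t}=1-\sigma^2$.

Suppose that $d=d(q,q')>0$. We say that the pair $(q,q')$ is \textbf{close} if $(q'-q)/d\in\cB$. We set $d_*=d$ for a close pair and $d_*=d^{16}$ otherwise.

\begin{theorem}\label{t:comp}
For every $\eps\in(0,1)$ there is $C$ such that the following holds for all $n$. If $q$ satisfies Condition \ref{c:BF}, $\Phi$ is increasing and topological, and $\Psi$ is topological, then
\[
|\Cov(\Phi(f),\Psi(g))|\le V_\Phi(n^{-\eps}d_*)^{1/2}+Cn^{-\eps/2000}.
\]
\end{theorem}

Here is the idea. Once all of the noise but a part of amplitude $\sigma$ is known, a topological function depends only on the noise near the few points where the field is roughly $\sigma$-singular. This is in the spirit of \cite{BMR,NS}. If $\sigma\ll d$, these points are typically not the same for $f$ and for $g$. The difficulty is that the points which matter for $\Phi$ are very far from typical. We use monotonicity and Yomdin's quantitative Sard theorem to show that their local environment is typical up to a factor $n^{o(1)}$.

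Exceptional times require a precise rate. Let $\pi(n)$ be the one-arm probability. We need decorrelation after a time $n^{-c}\pi(n)$, which is why it matters that $d_*=d$ for close pairs. The required bound on $V_\Phi$ is proved in Section \ref{s:rate}. It combines the Schramm-Steif theorem with a strict inequality between the two-arm probability and $\pi(n)^2$. For Bernoulli percolation, this inequality is due to Radhakrishnan and Tassion \cite{RT}, and its relevance to exceptional times goes back to \cite{SS}. Our proof of it uses no separation of arms.

\subsection{What remains open}

The dimensions are not computed here. The predictions of \cite{GV} are $67/72$ for the Ornstein-Uhlenbeck dynamics and $31/36$ for horizontal planes, and the same reasoning suggests $31/36$ for the heat flow. We also do not prove that the heat flow has times with an unbounded nodal \emph{line}.

\medskip\noindent\textbf{Notations and standard facts.}
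Throughout, $n$ is large and $\rho=n^\eta$, where $\eta>0$ is a small parameter chosen at the end of each proof. A quantity is \textbf{negligible} if it is $O(n^{-k})$ for every $k$. An event holds \textbf{w.o.p.} (with overwhelming probability) if its complement has negligible probability. We write $X\lesssim Y$ if $X\le C\rho^{C'}Y$ plus a negligible term, where $C'$ does not depend on $\eta$.

Let $\pi(r,R)$ be the probability that $\{f>0\}$ connects $\partial\Lambda_r$ to $\partial\Lambda_R$, and let $\pi(R)=\pi(1,R)$. Let $\pi_2(r,R)$ be the probability that both $\{f>0\}$ and $\{f<0\}$ do so. These are equal to $1$ if $r\ge R$. In (F2)--(F4) we assume Condition \ref{c:BF}.

\begin{itemize}
\item[(F1)] Fix $k$ and let $U\subseteq\R^2$. W.o.p.\ the $C^k(D_n)$ norm of $q\star(\1_UW)$ is at most $\rho^{1/2}$, and its $C^k$ norm on the points of $D_n$ at distance at least $\rho/2$ from $U$ is negligible. Let $\bar f$ be the field obtained by smoothly cutting off $q$ at radius $\rho/2$. Then $\|f-\bar f\|_{C^k(D_n)}$ is w.o.p.\ negligible. These statements follow from the Sobolev embedding and Gaussian concentration.
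\item[(F2)] If $\Phi$ is increasing, takes values in $[0,1]$ and depends on the field in $\Lambda_R$, $R\ge1$, then $\E[\Phi(f+\ell)-\Phi(f-\ell)]\le CR\ell$. This is the Cameron-Martin bound of \cite{MV}. In particular $\E|\Phi(f)-\Phi(\bar f)|$ is negligible if $R\le n^2$.
\item[(F3)] Harris-Pitt inequality \cite{Pitt}: two bounded functions of $W$ that do not decrease under non-negative shifts of $W$ are positively correlated. This remains true given the noise in any fixed region.
\item[(F4)] Box-crossing \cite{BG}: the crossing probabilities of the large dilates of a fixed quad are bounded away from $0$ and $1$. Moreover $\pi(R)\le CR^{-c}$, and for $1\le r\le r'\le R$,
\[
\pi(r,R)\ge c(r/R)^C,\qquad \pi(r,R)\ge c\,\pi(r,r')\pi(r',R).
\]
\end{itemize}

\section{Proof of the comparison with independent noise}\label{s:comp}

We prove Theorem \ref{t:comp} in five steps and then deduce Theorem \ref{t:dicho}.

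\step{Step 1. A covariance formula.}
For $\sigma\in(0,1]$, write $W=\sqrt{1-\sigma^2}\,W^0+\sigma W^1$ with $W^0,W^1$ independent white noises. Omitting $\sigma$ from the notation, set
\begin{align*}
F&=\sqrt{1-\sigma^2}\,q\star W^0,& M(v)&=\E\,\Phi(v+\sigma q\star W^1),\\
G&=\sqrt{1-\sigma^2}\,q'\star W^0,& N(v)&=\E\,\Psi(v+\sigma q'\star W^1).
\end{align*}
Let $\nabla M(v)\in L^2(\R^2\times E)$ be the gradient at $0$ of $h\mapsto M(v+q\star h)$. It equals $\sigma^{-1}\E[\Phi(v+\sigma q\star W^1)W^1]$, so its norm is at most $1/\sigma$. Define $\nabla N$ in the same way with $q'$, and put $\cD(\sigma)=\E\|\nabla M(F)\|^2$.

View $W$ as the value at time $1$ of a cylindrical Brownian motion. At time $1-\sigma^2$, the martingales associated with $\Phi(f)$ and $\Psi(g)$ are $M(F)$ and $N(G)$. It\^o's isometry gives
\begin{equation}\label{e:cov}
\Cov(\Phi(f),\Psi(g))=\int_0^1\E\langle\nabla M(F),\nabla N(G)\rangle\,2\sigma\,d\sigma,
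\qquad V_\Phi(\sigma)=\int_\sigma^1\cD(\sigma')\,2\sigma'\,d\sigma',
\end{equation}
and also $\int_0^1\E\|\nabla N(G)\|^2\,2\sigma\,d\sigma\le1$.

The \textbf{blocks} are the squares of the grid $\rho\Z^2$ that meet $\Lambda_{2n^2}$. The rest of the plane is denoted by $z_\infty$. Let $\nabla_z$ be the restriction of $\nabla$ to $z\times E$. By Bessel's inequality,
\begin{equation}\label{e:bessel}
\|\nabla_zM(F)\|^2\le\sigma^{-2}\Var\big(\E[\Phi(f)\mid W^0,\1_zW^1]\ \big|\ W^0\big),
\end{equation}
and likewise for $N$. In Steps 2 to 4 we assume that
\[
n^{-10}\le\sigma\le\rho^{-4},\qquad\text{and we set } s=\rho\sigma .
\]

\step{Step 2. The gradients live near singular points.}
Let $z^+$ be the set of points of $D_n$ within $\ell^\infty$-distance $\rho$ of $z$. Let $\Sing_z$ be the set of functions that are $s$-singular at some point of $z^+$. It is empty for $z=z_\infty$.

\begin{lemma}\label{l:loc}
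For every block $z$ and for $z=z_\infty$, the quantities $\E[\|\nabla_zM(F)\|^2\1_{F\notin\Sing_z}]$ and $\E[\|\nabla_zN(G)\|^2\1_{G\notin\Sing_z}]$ are negligible.
\end{lemma}

\begin{proof}
Monotonicity plays no role here, so we treat $N$. Let $\tilde g$ be obtained from $g$ by resampling $\1_zW^1$. By \eqref{e:bessel}, it suffices to show that w.o.p.\ either $G\in\Sing_z$ or $g$ and $\tilde g$ have the same type.

Suppose that $G\notin\Sing_z$, and consider the segment from $g$ to $\tilde g$. By (F1), w.o.p.\ every function of this segment is within $s/2$ of $G$ in $C^1(z^+)$, so it is not $0$-singular in $z^+$. Outside $z^+$ it is within a negligible $C^1$ distance of $g$. By \eqref{e:onept} in the appendix, w.o.p.\ it is not $0$-singular there either.
\end{proof}

\step{Step 3. Oscillations are controlled by the energy.}
For a block $z$ with center $c_z$, let
\[
w_z(y)=\big(1+|y-c_z|^2/\rho^2\big)^{-3},\qquad h_z=w_z\otimes\textstyle\int q(x)\,dx,\qquad H_z=q\star h_z .
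\]
The function $H_z$ is the convolution of $w_z$ with $x\mapsto\langle q(x),\int q\rangle_{L^2(E)}$, a non-negative Schwartz function of integral $2\pi\lambda^2$. Hence $H_z\ge cw_z$, and $H_z$ and each of its derivatives are bounded by a constant times $w_z$. Also $\|h_z\|\le C\rho$. By (F1), for any set $U$ within distance $4\rho$ of $z$,
\begin{equation}\label{e:dom}
|q\star(\1_UW)|\le\rho H_z\quad\text{on }D_n\qquad\text{w.o.p.}
\end{equation}
Set $A=\rho^{-2}$ and
\[
\Delta_z(v,b)=M(v+bH_z)-M(v-bH_z),\qquad \Delta_z=\Delta_z(F,A).
\]

\begin{lemma}\label{l:energy}
We have $\sum_z\E[\Delta_z^2]\lesssim\sigma\,\cD(\sigma)$.
\end{lemma}

The factor $\sigma$ is the point of the lemma. It comes from the following case of Yomdin's quantitative Sard theorem \cite{Yom}. \emph{Let $k\ge3$ and $0<\delta\le L$. Let $v$ be a function on a unit square or a unit segment with $\|v\|_{C^k}\le L$. Then the set $\{v(x):|\nabla v(x)|\le\delta\}$ is covered by $C_k(L/\delta)^{2/k}$ intervals of length $\delta$.}

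\begin{proof}
Let $|b|\le A$. Since $\|bh_z\|\le C/\rho$, the Cameron-Martin density of the shift $F\mapsto F+bH_z$ is bounded in $L^2$, and it is at most $2$ w.o.p. So for every functional $0\le Y\le n^{20}$,
\begin{equation}\label{e:CM}
\E\,Y(F+bH_z)\le2\,\E\,Y(F)+\text{negligible}.
\end{equation}
Put $w_{zz'}=w_z(c_{z'})$. We have $\Delta_z=\int_{-A}^A\langle\nabla M(F+bH_z),h_z\rangle\,db$. By Lemma \ref{l:loc} and \eqref{e:CM}, up to a term that is negligible in $L^2$,
\begin{equation}\label{e:osc}
\Delta_z\le C\rho\sum_{z'}w_{zz'}\int_{T_{zz'}}\|\nabla_{z'}M(F+bH_z)\|\,db,
\end{equation}
where $T_{zz'}=\{b\in[-A,A]:F+bH_z\in\Sing_{z'}\}$.

Fix $k\ge20/\eta$ and consider $v=w_{zz'}F/H_z$ on the unit grid squares of $D_n$ that meet $(z')^+$. W.o.p.\ its $C^k$ norm there is at most $\rho$. If $F+bH_z$ is $s$-singular at $(x,S)$ with $x\in(z')^+$, then
\[
|v(x)+bw_{zz'}|+|\nabla_Sv(x)|\le Cs .
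\]
We apply Yomdin's theorem on each of the $O(\rho^2)$ unit squares and edges, and note that each vertex contributes a single interval. Since $(\rho/s)^{2/k}\le\rho$, the Lebesgue measure of $T_{zz'}$ is $\lesssim\sigma/w_{zz'}$.

Now apply Cauchy-Schwarz in \eqref{e:osc}, first to each integral and then to the sum. As $\sum_{z'}w_{zz'}^{1/2}\le C$, we obtain
\[
\E[\Delta_z^2]\lesssim\sigma\sum_{z'}w_{zz'}^{1/2}\int_{-A}^A\E\|\nabla_{z'}M(F+bH_z)\|^2\,db .
\]
To conclude, use \eqref{e:CM} again and sum over $z$.
\end{proof}

\step{Step 4. Local resampling.}
Let $Y$ be a function of a white noise. We write $Y=\sum_JY_J$ for its Efron-Stein decomposition, where $J$ ranges over the sets made of blocks and possibly $z_\infty$. We put $\Inf_z(Y)=\sum_{J\ni z}\E[Y_J^2]$.

\begin{lemma}\label{l:resample}
For every block $z$ we have $\Inf_z(M(F))\lesssim\E[\Delta_z^2]$. If moreover $2s\le d_*$, then
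\[
\E\big[\|\nabla_zM(F)\|^2\,\1_{F\in\Sing_z}\1_{G\in\Sing_z}\big]\lesssim\sigma^{-1}(\sigma/d_*)^{1/640}\,\E[\Delta_z^2].
\]
\end{lemma}

\begin{proof}
Let $U$ be the $4\rho$-neighbourhood of $z$ and let $\zeta=\rho^{-4}$. On $U$, write
\[
W^0=\sqrt{1-\zeta^2}\,W^{00}+\zeta W'
\]
with independent white noises, and let $W^{00}=W^0$ outside $U$. Let $F_0,G_0$ be the conditional expectations of $F,G$ given $W^{00}$. By \eqref{e:dom}, w.o.p.\ $|F-F_0|\le\frac A4H_z$. Since $M$ is increasing and $2s\le A/4$, w.o.p.
\begin{equation}\label{e:sandwich}
\Delta_z(F,2s)\le\Delta_z(F_0,A/2)\le\Delta_z .
\end{equation}

Let $\tilde F$ be obtained from $F$ by resampling $W'$. For the same reason, w.o.p.
\[
|M(F)-M(\tilde F)|\le\Delta_z(F_0,A/2).
\]
The noises that define $F$ and $\tilde F$ have correlation $1-\zeta^2$ on $U\supseteq z$ and coincide elsewhere. Hence $\E[(M(F)-M(\tilde F))^2]\ge2\zeta^2\Inf_z(M(F))$. This proves the first claim.

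For the second claim, let $m(b)$ be the conditional expectation given $W^0$ of
\[
\Phi\big(F+\sigma q\star(\1_{z^c}W^1)+bH_z\big).
\]
By \eqref{e:dom}, w.o.p.\ $\E[\Phi(f)\mid W^0,\1_zW^1]$ lies between $m(-s)$ and $m(s)$. By \eqref{e:dom} again, $m(s)\le M(F+2sH_z)$ and $m(-s)\ge M(F-2sH_z)$ up to negligible terms. Thus \eqref{e:bessel} and \eqref{e:sandwich} give, w.o.p.,
\[
\|\nabla_zM(F)\|^2\lesssim\sigma^{-2}\Delta_z(F_0,A/2)^2 .
\]
The right-hand side is a function of $W^{00}$.

On $z^+$, the pair $(F,G)$ is w.o.p.\ within a negligible $C^3$ distance of
\[
(F_0,G_0)+\zeta\sqrt{1-\sigma^2}\,(q\star W',q'\star W').
\]
By (F1), this last pair w.o.p.\ satisfies the norm bounds required in Lemma \ref{l:two}. We apply that lemma conditionally on $W^{00}$, with $2s$ in place of $s$. The conditional probability that the norm bounds hold and both functions are $2s$-singular in $z^+$ is $\lesssim\sigma(\sigma/d_*)^{1/640}$. The claim now follows from the second inequality of \eqref{e:sandwich}.
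\end{proof}

\step{Step 5. Conclusion.}
Let $\sigma_+=n^{-\eps}d_*$ and $\eta\le\eps/5$. We split the first integral of \eqref{e:cov} into three ranges and use Cauchy-Schwarz on each.

The range $\sigma\ge\sigma_+$ contributes at most $V_\Phi(\sigma_+)^{1/2}$.

The range $\sigma\le n^{-10}$ contributes at most $\E[\Var(\Phi(f)\mid W^0)]^{1/2}$, evaluated at $\sigma=n^{-10}$. For this value of $\sigma$, w.o.p.\ $f$ has the type of $F$ unless $F$ is $n^{-9}$-singular somewhere in $D_n$. By \eqref{e:onept}, the contribution is $\lesssim n^{-5/2}$.

For $n^{-10}\le\sigma\le\sigma_+$, Lemmas \ref{l:energy} and \ref{l:resample} give
\[
\sum_z\E\big[\|\nabla_zM(F)\|^2\,\1_{F\in\Sing_z}\1_{G\in\Sing_z}\big]\lesssim n^{-\eps/640}\,\cD(\sigma).
\]
By Lemma \ref{l:loc}, the two indicators can be inserted in $\sum_z\E\langle\nabla_zM(F),\nabla_zN(G)\rangle$ at a negligible cost. So this range contributes $\lesssim n^{-\eps/1280}$. Taking $\eta$ small in terms of $\eps$ proves Theorem \ref{t:comp}. \qed

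\begin{proof}[Proof of Theorem \ref{t:dicho}]
Take $\Phi=\1_{\Cross(nQ)}$ and $\Psi(g)=\E[\Phi(f)\mid\Type_n(g)]$. Their covariance is the variance to be estimated. By \cite[Theorem 1.1]{GV}, there is a universal $\alpha_0\in(0,1)$ such that the Ornstein-Uhlenbeck covariance of $\Phi$ is at most $Cn^{-\alpha_0}$ at all times $t\ge n^{-\alpha_0}$. Hence $V_\Phi(\sigma)\le Cn^{-\alpha_0}$ for $\sigma\ge n^{-\alpha_0/2}$. Apply Theorem \ref{t:comp} with $\eps=\alpha_0/4$, and take $\alpha=\eps/2000$.
\end{proof}

\section{A decorrelation time smaller than the one-arm probability}\label{s:rate}

In this section $q$ satisfies Condition \ref{c:BF}. Fix an integer $K\ge18$. For an integer $m\in[n,2n)$, let $\mathcal C_{n,m}$ be the event that the positive set contains both
\begin{itemize}
\item a circuit around the origin in $\Lambda_{m+4n}\setminus\Lambda_{m+2n}$, and
\item a path from $\partial\Lambda_m$ to $\partial\Lambda_{m+6Kn}$.
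\end{itemize}
The function
\[
\Phi_n=\frac1n\sum_{n\le m<2n}\1_{\mathcal C_{n,m}}
\]
is increasing and topological. The average over $m$ spares us any estimate near boundaries.

\begin{proposition}\label{p:rate}
There is a universal $\eps>0$, and for each $K$ a constant $C$, with the following property. If $(q,q')$ is close, $d(q,q')\ge n^{-\eps}\pi(n)$ and $\Psi$ is topological on $D_n$, then
\[
|\Cov(\Phi_n(f),\Psi(g))|\le Cn^{-\eps/2000}.
\]
\end{proposition}

\subsection{A strict inequality for two arms}

\begin{lemma}\label{l:strict}
There is a universal $c_0\in(0,1)$ such that, for $1\le r\le R\le n$,
\[
\pi_2(r,R)\lesssim(r/R)^{c_0}\pi(r,R)^2 .
\]
\end{lemma}

\begin{proof}
By (F4) we may assume that $r\ge\rho^2$, and by (F2) we may work with $\bar f$. Let $Y$ and $Y'$ be the indicators of the positive arm and of the negative arm. Choose $m\ge\frac1{12}\log(R/r)-C$ radii $r_i$ such that the annuli $\{e^{-5}r_i\le|x|\le e^5r_i\}$ are disjoint and lie in $\Lambda_R\setminus\Lambda_r$. In each of them, we will force the two arms to cross one quad in transverse directions.

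Fix $i$ and use the coordinates $(u,\theta)$, where $|x|=r_ie^u$ and $\theta=\arg x$. For a small $\delta>0$ and integers $0\le l\le1/(4\delta)$, let
\[
Q_l=\{|u|\le1+l\delta,\ |\theta|\le1-l\delta\},
\]
and let $B_l$ be the event that $Q_l$ has a positive crossing in the $u$-direction. These events decrease with $l$. By (F4), $\Var(\1_{B_l})\ge c_1$ for a universal $c_1>0$. By the pigeonhole principle, if $\delta$ is a small enough universal constant, there is an $l$ with
\begin{equation}\label{e:pigeon}
\P[B_{l-3}\setminus B_{l+3}]\le c_1/8 .
\end{equation}
Write $w=1+l\delta$ and $h=1-l\delta$. Let $X_i$ be the noise within distance $\rho$ of $Q_l$, so that $X_i$ determines $B_l$. Sets at distance of order $\delta$ in our coordinates are at Euclidean distance much larger than $\rho$, so $\bar f$ uses disjoint parts of the noise on them.

Let $\cX_i$ be the $\sigma$-algebra generated by $X_i,\dots,X_m$, with $\cX_{m+1}$ trivial. We claim that
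\begin{equation}\label{e:gain}
\Cov\big(\E[Y\mid\cX_i],\E[Y'\mid\cX_i]\ \big|\ \cX_{i+1}\big)\le-c\,\E[Y\mid\cX_{i+1}]\,\E[Y'\mid\cX_{i+1}].
\end{equation}
Given the claim, (F3) and induction on $i$ yield
\[
\E[YY']\le\E\big[\E[Y\mid\cX_1]\,\E[Y'\mid\cX_1]\big]\le(1-c)^m\,\E[Y]\,\E[Y'],
\]
which proves the lemma.

To prove \eqref{e:gain}, we define a wiring event $L$ and a barrier event $O$. Let $L_0$ be the event that there are positive paths from $\partial\Lambda_r$ to $\{u=-3\}$ inside $\{u\le-3\}$, and from $\{u=3\}$ to $\partial\Lambda_R$ inside $\{u\ge3\}$. Let $L$ be the event that $L_0$ holds and that, for both signs, the positive set contains
\begin{itemize}
\item a circuit around the origin in $\{3\le\pm u\le4\}$;
\item a crossing of $\{w+\delta\le\pm u\le4,\ |\theta|\le h\}$ in the $u$-direction;
\item a crossing of $\{w+\delta\le\pm u\le w+3\delta,\ |\theta|\le h\}$ in the $\theta$-direction.
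\end{itemize}
Let $O$ be the event that the negative set contains
\begin{itemize}
\item a crossing of each of $\{|u|\le w,\ h+\delta\le\pm\theta\le h+3\delta\}$ in the $u$-direction;
\item a crossing of $\{|u|\le w,\ h+\delta\le\theta\le2\pi-h-\delta\}$ in the $\theta$-direction.
\end{itemize}
On $L\cap B_{l+3}$ the positive arm exists. On $O$, a positive arm must cross the band $\{|u|\le w\}$ inside $\{|\theta|\le h+3\delta\}$, so that $B_{l-3}$ holds.

Neither $L$ nor $O$ depends on $X_i$, and $O$ is independent of $\cX_1$. Since $Y\le\1_{L_0}$, (F3) and (F4) give
\[
\beta:=\P[L\mid\cX_{i+1}]\,\P[O]\ge c\,\E[Y\mid\cX_{i+1}].
\]
The events $L$ and $O\cap B_{l-3}$ depend on disjoint parts of the noise, and so do $O$ and $L\cap B_{l+3}$. Using (F3) for the lower bound, we get
\[
\beta\,\P[B_{l+3}\mid X_i]\le\E[Y\1_{L\cap O}\mid\cX_i]\le\beta\,\P[B_{l-3}\mid X_i].
\]
By \eqref{e:pigeon}, we can therefore write $\E[Y\1_{L\cap O}\mid\cX_i]=\beta\xi$, where $\xi\in[0,1]$ and
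\[
\E\big[\,|\xi-\1_{B_l}|\ \big|\ \cX_{i+1}\big]\le c_1/8 .
\]

For $Y'$, make the same construction with the two colours exchanged and with $w$ and $h$ exchanged. Then move all the regions by a fixed diffeomorphism that is the quarter-turn on $\{u^2+\theta^2\le4\}$ and the identity outside $\{u^2+\theta^2\le9\}$. By planar duality, the roles of $B_{l+3}$ and $B_{l-3}$ are now played by $B_{l-3}^c$ and $B_{l+3}^c$. We obtain events $L',O'$ with $\E[Y'\1_{L'\cap O'}\mid\cX_i]=\beta'\xi'$. Here $\beta'\ge c\,\E[Y'\mid\cX_{i+1}]$, and $\xi'$ is within $c_1/8$ of $1-\1_{B_l}$ in the same sense.

Both $Y\1_{L\cap O}$ and $Y-Y\1_{L\cap O}$ are increasing in $X_i$, and the two analogous parts of $Y'$ are decreasing in $X_i$. So the left-hand side of \eqref{e:gain} is a sum of four terms, all non-positive by (F3). One of them is
\[
\beta\beta'\Cov(\xi,\xi'\mid\cX_{i+1})\le\beta\beta'\big(-\Var(\1_{B_l})+c_1/2\big)\le-c_1\beta\beta'/2 .
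\]
This proves \eqref{e:gain}.
\end{proof}

\subsection{The randomized algorithm}

Let $\Gamma_m$ be the union of the four square boundaries that appear in $\mathcal C_{n,m}$ and of the part of the line $\{x_2=m-n\}$ inside the largest square. Reveal the noise in the blocks needed to know $\bar f$ near $\Gamma_m$. Then, block by block, follow all the nodal lines of $\bar f$ that meet $\Gamma_m$ inside the largest square.

This algorithm determines whether $\bar f\in\mathcal C_{n,m}$. Indeed, the remaining nodal lines are loops contained in the simply connected faces of $\Gamma_m$, and such loops affect neither crossings nor circuits.

Let $\delta_n$ be the largest probability that a given block is revealed, when $m$ is uniform. A block at distance $D$ from $\Gamma_m$ is revealed only if a nodal line joins $\Gamma_m$ to the $C\rho$-neighbourhood of the block. For $D\ge\rho$, the proportion of $m$ for which a given block is within distance $D$ of $\Gamma_m$ is $O(D/n)$. Summing over dyadic $D\le n$, and using Lemma \ref{l:strict} and (F4),
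\[
\delta_n\lesssim\sum_D\frac Dn\,\pi_2(C\rho,D)\lesssim\sum_D\frac Dn\,D^{-c_0}\,\frac{\pi(n)^2}{\pi(D,n)^2}.
\]

Next, with probability at least $c$, the rectangle $[-3n,3n]\times[0,n]$ has a positive horizontal crossing in its top third and a negative one in its bottom third. A nodal line then crosses the rectangle and meets $\{0\}\times[0,n]$. A union bound gives $\pi_2(D,n)\ge cD/n$. By Lemma \ref{l:strict} again, $(D/n)^{1-c_0}\lesssim\pi(D,n)^2$. Hence
\begin{equation}\label{e:reveal}
\delta_n\lesssim n^{-c_0}\pi(n)^2 .
\end{equation}

The Schramm-Steif theorem \cite{SS} now gives, for $Y=\Phi_n(\bar f)$ and $k\ge1$,
\begin{equation}\label{e:SS}
\sum_{|J|=k}\E[Y_J^2]\le k\delta_n .
\end{equation}
Since $Y$ is an average and the blocks are not bits, we recall the argument. Let $P=\sum_{|J|=k}Y_J$. Let $\mathcal A$ be the information revealed by the algorithm, including $m$, and let $\mathcal R$ be the set of revealed blocks. Given $\mathcal A$, the other blocks keep their law, and the $Y_J$ with $|J|=k$ and $J\cap\mathcal R=\emptyset$ are Efron-Stein components of $P$. So
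\[
\E[P^2\mid\mathcal A]\ge\E[P\mid\mathcal A]^2+\sum_{|J|=k,\ J\cap\mathcal R=\emptyset}\E[Y_J^2].
\]
Taking expectations gives $\E[\E[P\mid\mathcal A]^2]\le k\delta_n\E[P^2]$. Since $\E[P^2]=\E[\1_{\bar f\in\mathcal C_{n,m}}\E[P\mid\mathcal A]]$, Cauchy-Schwarz gives \eqref{e:SS}.

\subsection{Proof of Proposition \ref{p:rate}}

We use the notation of Section \ref{s:comp} with $\Phi=\Phi_n$, and write $V=V_{\Phi_n}$. The Efron-Stein components of $M(F)=\E[\Phi_n(f)\mid W^0]$ have smaller norms than those of $\Phi_n(f)$. By (F2) and \eqref{e:SS}, up to a negligible term, for all $k\le n^{20}$,
\[
\sum_z\Inf_z(M(F))\ge k\big(V(\sigma)-2k^2\delta_n\big).
\]
Here the sum is over blocks; $z_\infty$ can be ignored because $\Phi_n(\bar f)$ does not depend on it. On the other hand, \eqref{e:cov} and Lemmas \ref{l:energy} and \ref{l:resample} show that, for almost every $\sigma\in[n^{-10},\rho^{-4}]$,
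\[
\sum_z\Inf_z(M(F))\lesssim2\sigma\cD(\sigma)=-V'(\sigma).
\]
So $-V'\ge\rho^{-C_1}k(V-2k^2\delta_n)$ up to a negligible term, with $C_1$ independent of $\eta$. Take $k=\lceil\rho^{C_1+1}/\sigma\rceil$ and integrate over $[\sigma/2,\sigma]$. With \eqref{e:reveal}, this gives
\[
V(\sigma)\lesssim k^2\delta_n+e^{-\rho/2}\lesssim\frac{n^{-c_0}\pi(n)^2}{\sigma^2}\qquad\text{for } 2n^{-10}\le\sigma\le\rho^{-4}.
\]
Let $\eps=c_0/6$ and $\sigma=n^{-2\eps}\pi(n)$. As $\pi(n)\ge\pi_2(1,n)\ge c/n$, this value is allowed for $\eta$ small, and then $V(\sigma)\le Cn^{-\eps}$. Since $n^{-\eps}d(q,q')\ge\sigma$, Theorem \ref{t:comp} completes the proof. \qed

\section{Decorrelation implies exceptional times}\label{s:exc}

We prove Theorem \ref{t:exc} by the second moment method, as in \cite{SS}. We need a correlation bound that is uniform in the length of the arm. It comes from the following multiplicative version of Newman's inequality for associated variables \cite{New}.

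\begin{lemma}\label{l:prod}
Let $X_1,\dots,X_{k+1}$ be the restrictions of $W$ to disjoint regions. For $1\le j\le k$, let $a_j,b_j\in[0,1]$ be increasing functions of $(X_j,X_{j+1})$ with expectations at least $p>0$. Then
\[
\E\Big[\prod_ja_jb_j\Big]\le\E\Big[\prod_ja_j\Big]\,\E\Big[\prod_jb_j\Big]\exp\Big(2p^{-8}\sum_{|i-j|\le1}\Cov(a_i,b_j)\Big).
\]
\end{lemma}

\begin{proof}
Set $a_j=b_j=1$ for $j\notin[1,k]$. Let $Z_i$ be the expectation of $\prod_ja_jb_j$ when, in the $b_j$'s, the variables $X_l$ with $l>i$ are replaced by independent copies. We must bound $Z_{k+1}/Z_0$.

Let $\kappa_i$ be the covariance of $a_{i-1}a_i$ and $b_{i-1}b_i$ with respect to $X_i$, all other variables being fixed. It is non-negative by (F3), and
\[
Z_i-Z_{i-1}=\E\Big[\kappa_i\prod_{j\ne i-1,i}a_jb_j\Big]\le\E[\kappa_i]\ \E\Big[\prod_{j\notin[i-2,i+1]}a_jb_j\Big]\le\E[\kappa_i]\,p^{-8}Z_{i-1}.
\]
In the first inequality we dropped the factors with $j=i-2$ and $j=i+1$, and used independence. The second inequality is (F3).

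By (F3) again, $\E[\kappa_i]$ is one of the non-negative terms of the same telescoping sum for $\Cov(a_{i-1}a_i,b_{i-1}b_i)$. Since $x+y-xy$ is increasing on $[0,1]^2$, this covariance is at most $\Cov(a_{i-1}+a_i,b_{i-1}+b_i)$. Multiplying the bounds on $Z_i/Z_{i-1}$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exc}]
Let $\eps$ be given by Proposition \ref{p:rate} and let $n_j=K^j$. The integer $K$ is fixed in Step 2, and we only use indices $j\ge j_0$, with $j_0$ large in terms of $K$. Write $\pi_t$ for the one-arm probabilities of $f_t$.

\step{Step 1. Localization.}
Let $X_j$ be the noise in $\Lambda_{n_{j+1}/2}\setminus\Lambda_{n_j/2}$. Let $f_t^{(j)}$ be the convolution of $q_t$ with the noise $(X_j,X_{j+1})$ alone. Set
\[
\varphi_j(t)=\Phi_{n_j}\big(f_t^{(j)}-n_j^{-10}\big),\qquad p_j(t)=\E[\varphi_j(t)].
\]
Thus $\varphi_j(t)$ is an increasing function of $(X_j,X_{j+1})$.

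The functional $\Phi_{n_j}$ depends on the field in $\Lambda_{8Kn_j}\setminus\Lambda_{n_j}$, which is at distance at least $n_j/2$ from the discarded noise. On this annulus, $f_t-f_t^{(j)}$ has a variance that is negligible in $n_j$, and it is uniformly H\"older continuous in $L^2$ as a function of $(t,x)$. By chaining and Gaussian concentration,
\begin{equation}\label{e:BC}
\sup_{t\in I}\ \sup_{\Lambda_{8Kn_j}\setminus\Lambda_{n_j}}|f_t-f_t^{(j)}|\le\tfrac12n_j^{-10}
\end{equation}
outside an event of probability negligible in $n_j$. So (F2) gives
\begin{equation}\label{e:L1}
\E|\varphi_j(t)-\Phi_{n_j}(f_t)|\le C_Kn_j^{-9}.
\end{equation}

By Borel-Cantelli, a.s.\ \eqref{e:BC} holds for all large $j$. Suppose that this is the case, and that $t$ belongs to the closure of $\{\varphi_j>0\}$ for every $j\ge j_0$. By continuity and the margin $\frac12n_j^{-10}$, for every large $j$ there is an $m$ with $f_t\in\mathcal C_{n_j,m}$. Whatever the values of $m$, the path at scale $n_j$ meets the circuits at scales $n_j$ and $n_{j+1}$. Therefore, almost surely,
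\begin{equation}\label{e:incl}
\bigcap_{j\ge j_0}\overline{\{t\in I:\varphi_j(t)>0\}}\subseteq\cE .
\end{equation}

\step{Step 2. The first moment.}
By (F3), (F4) and \eqref{e:L1}, we have $p_j(t)\ge c_2\,\pi_t(n_j,n_{j+1}/2)$ with $c_2$ independent of $K$. In particular $p_j(t)\ge p:=K^{-C_2}$, with $C_2$ independent of $K$. Fix $K$ such that $c_2\ge K^{-\eps/4}$.

Apply (F2) with $n=n_k$ and $\eta=\eps/(4C_2)$. For $\bar f$, the arm events across the annuli $\Lambda_{n_{j+1}/2}\setminus\Lambda_{n_j}$ with $\rho\le n_j<n_k$ are independent. So, up to a negligible term,
\[
\pi_t(n_k)\le c_2^{-k}\prod_{j:\ \rho\le n_j<n_k}p_j(t).
\]
The factors with $n_j<\rho$ have a product at least $(K\rho)^{-C_2}$. From now on constants may depend on $K$, and we have shown that
\begin{equation}\label{e:first}
\prod_{j_0\le j<k}p_j(t)\ge c\,n_k^{-\eps/2}\,\pi_t(n_k).
\end{equation}

\step{Step 3. The second moment.}
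Let $P_k(t)=\prod_{j_0\le j\le k}\varphi_j(t)$. Fix $s\ne t$ and let $d=d(q_s,q_t)$. Let $k_0\ge j_0$ be the first index such that $n_{k_0}^{-\eps}\pi_t(n_{k_0})\le d$. The pair $(q_t,q_s)$ is close. So Proposition \ref{p:rate} and \eqref{e:L1} give
\[
\Cov(\varphi_i(t),\varphi_j(s))\le Cn_i^{-\eps/2000}\qquad\text{for } i\ge k_0,\ |i-j|\le1 .
\]
Apply Lemma \ref{l:prod} with $b_j=\varphi_j(s)$, with $a_j=\varphi_j(t)$ for $j\ge k_0$, and with $a_j=1$ for $j<k_0$. Then use (F3) to restore the missing factors. This gives
\[
\E[P_k(s)P_k(t)]\le C\,\E[P_k(s)]\,\E[P_k(t)]\prod_{j_0\le j<k_0}p_j(t)^{-1}.
\]

Suppose that $k_0>j_0$. By minimality of $k_0$ and (F4), $n_{k_0}^{-\eps}\pi_t(n_{k_0})\ge cd$. So \eqref{e:first} bounds the last product by $Cd^{-1}n_{k_0}^{-\eps/2}$. Also $d\ge n_{k_0}^{-\eps}\pi_t(n_{k_0})\ge cn_{k_0}^{-2}$. Hence the product is at most $Cd^{-1+\eps/4}$, and this is trivially true if $k_0=j_0$. By Condition \ref{c:path}, uniformly in $k$,
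\begin{equation}\label{e:second}
\frac{\E[P_k(s)P_k(t)]}{\E[P_k(s)]\,\E[P_k(t)]}\le C|t-s|^{-1+\eps/4}.
\end{equation}

\step{Step 4. The lower bound on the dimension.}
Consider the random measures
\[
\nu_k(dt)=\frac{P_k(t)}{\E[P_k(t)]}\,dt
\]
on $I$. Their expected mass is $|I|$. By \eqref{e:second}, the expectation of the energy $\iint|t-s|^{-\eps/8}\nu_k(ds)\nu_k(dt)$ is bounded in $k$, and so is the second moment of the mass.

By the Paley-Zygmund and Markov inequalities, with positive probability there are infinitely many $k$ for which $\nu_k$ has mass at least $|I|/2$ and energy at most a fixed constant. A weak limit along such $k$ is a non-zero measure of finite energy. By \eqref{e:incl} it is carried by $\cE$.

The existence of such a measure is an analytic, hence universally measurable, event. It is invariant under the spatial translations of $W$, so by ergodicity it has probability one. Frostman's criterion gives $\dim_H\cE\ge\eps/8$ almost surely.

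\step{Step 5. The upper bound on the dimension.}
Let $I'\subseteq I$ be an interval of length $\ell$, let $t_0\in I'$ and let $R=\ell^{-a/4}$. By Condition \ref{c:path} and chaining, $|f_t-f_{t_0}|\le\ell^{a/2}$ on $I'\times\Lambda_R$ outside an event of probability $O(\ell)$. By (F2) and (F4), the probability that $\{f_t>0\}$ connects $\Lambda_1$ to infinity for some $t\in I'$ is at most
\[
\pi_{t_0}(R)+CR\,\ell^{a/2}+C\ell\le C\ell^{ca}.
\]
These times therefore form a set of dimension at most $1-ca$. A countable union over translates of $\Lambda_1$ finishes the proof.
\end{proof}

\appendix

\section{An estimate for simultaneous singular points}\label{s:app}

Let $q,q'$ be as in Theorem \ref{t:comp}, and let $d=d(q,q')$. Let $\Lambda\subseteq D_n$ be a rectangle with sides of length at most $3\rho$. Let $F_0,G_0$ be deterministic smooth functions, let $\rho^{-4}/2\le\zeta\le1$, and set
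\[
F=F_0+\zeta\,q\star W,\qquad G=G_0+\zeta\,q'\star W .
\]
Let $\Omega$ be the event that the $C^3(\Lambda)$ norms of $F$ and $G$ are at most $\rho$ and, if the pair is close, that $\|F-G\|_{C^1(\Lambda)}\le\rho d$.

\begin{lemma}\label{l:two}
For $n^{-10}\le s\le d_*$, uniformly in $F_0$ and $G_0$,
\[
\P\big[\Omega,\ F\text{ and }G\text{ are each $s$-singular somewhere in }\Lambda\big]\lesssim s\,(s/d_*)^{1/640}.
\]
\end{lemma}

\begin{proof}
All events are intersected with $\Omega$. Only $O(\rho^2)$ strata meet $\Lambda$, so we may fix a stratum $S$ for $F$ and a stratum $S'$ for $G$.

\step{Step 1. One singular point.}
The spectral density of a normalized kernel of $\cB$ is a probability density with uniformly bounded supremum and moments. So it cannot concentrate near the zero set of a polynomial of degree at most two. It follows that the vector of all derivatives of order at most two of $F$, or of $G$, at a given point has a density $\lesssim1$.

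Take an $s$-net of $S\cap\Lambda$. It has $\lesssim s^{-\dim S}$ points. If $F$ is $s$-singular on $S$, then $|F|+|\nabla_SF|\le C\rho s$ at one of these points. At each point, this has probability $\lesssim s^{1+\dim S}$. So $F$ is $s$-singular with probability $\lesssim s$, and the same holds for $G$. The argument is valid for every $s\in(0,1]$. Together with (F1), it shows that
\begin{equation}\label{e:onept}
\P[q'\star W\text{ is $s$-singular somewhere in }D_n]\lesssim n^4s,
\end{equation}
and likewise for $q$.

Call a singular point $\tau$-degenerate if the Hessian along the stratum has an eigenvalue in $[-\tau,\tau]$. For $\tau\ge s$, this confines the Hessian at the nearest point of the net to a set of volume $\lesssim\tau$. So the probability that $F$ or $G$ has a $\tau$-degenerate $s$-singular point is $\lesssim s\tau$.

\step{Step 2. Transversal pairs.}
Let $a,\tau\in(0,1]$ with $s\le\tau^2$. Consider the event that $F$ and $G$ have $s$-singular points $x$ and $y$, neither of them $\tau$-degenerate, such that the sine of the angle between $q^x$ and $q'^y$ is at least $a$. We claim that its probability is
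\begin{equation}\label{e:transv}
\lesssim s^2a^{-8}\tau^{-12}.
\end{equation}

Let $b=a\tau^2\rho^{-C_3}$, with $C_3$ a large constant. Cut $S\cap\Lambda$ and $S'\cap\Lambda$ into convex cells of diameter at most $b$. There are $\lesssim b^{-4}$ pairs of cells. Fix a pair of cells containing points $x_0,y_0$ for which the sine is at least $a$. Condition on the component of $W$ orthogonal to the plane spanned by $q^{x_0}$ and $q'^{y_0}$. The projection $w$ of $\zeta W$ on this plane has a density $\lesssim1$, and $|w|\le\rho$ w.o.p. Write $F_w$ for $F$ as a function of $w$, and cover $\{|w|\le\rho\}$ by $\lesssim b^{-2}$ squares of side $b$.

Suppose that two values $w,w'$ in the same square both realize the event in our pair of cells. Let $x,x'$ be the corresponding singular points of $F_w,F_{w'}$, and let $r=|w-w'|\le2b$. We have $|\nabla_SF_w(x')|\lesssim s+r$. Since $x$ is not $\tau$-degenerate and $\rho b\ll\tau$, this gives $|x-x'|\lesssim(s+r)/\tau$. Taylor's formula and $s\le\tau^2$ then give $|F_w(x')|\lesssim s+r^2/\tau^2$. As $F_w(x')-F_{w'}(x')=\langle q^{x'},w-w'\rangle$ and $\|q^{x'}-q^{x_0}\|\le Cb$, we get
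\[
|\langle q^{x_0},w-w'\rangle|\lesssim s+br/\tau^2 .
\]
The same bound holds with $q'^{y_0}$ in place of $q^{x_0}$. Hence $ar\lesssim s+br/\tau^2$. For $C_3$ large this means that $r\lesssim s/a$. So in each square, the values of $w$ that realize the event have area $\lesssim(s/a)^2$. The total probability is $\lesssim b^{-6}(s/a)^2$, which is \eqref{e:transv}.

\step{Step 3. The case $s\le d^{16}$.}
By the definition of $d$, the sine above is always at least $d$. Take $a=d$ and $\tau=s^{1/26}$. Steps 1 and 2 bound the probability by
\[
\lesssim s\tau+s^2d^{-8}\tau^{-12}\le2s^{1+1/26}.
\]
This proves the lemma in this case, and in particular for all pairs that are not close.

\step{Step 4. Close pairs with $d^{16}<s\le d$.}
Take $\tau=d^{1/40}$ and $a=\tau^2$. If $\tau\ge\rho^{-2}$, then $1\lesssim s$ and there is nothing to prove. So assume that $\tau<\rho^{-2}$. Degenerate points contribute $\lesssim s\tau$. Let $x\in S$ and $y\in S'$ be non-degenerate singular points of $F$ and $G$. There are three cases.

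\emph{(i) $|x-y|\ge a$.} The sine of the angle between $q^x$ and $q^y$ is at least $ca$, and $\|q'-q\|\le Cd\ll a$. By \eqref{e:transv}, this case contributes $\lesssim s^2d^{-7/10}\le sd^{3/10}$.

\emph{(ii) $|x-y|<a$ and $S\neq S'$.} Distinct parallel strata are at distance at least $1$. So some coordinate direction $i$ is tangent to exactly one of $S$ and $S'$. If it is tangent to $S$, then $y_i\in\Z$ and $x_i$ is within $a$ of an integer. This reduces the number of relevant net points in Step 1 by a factor of order $a$. If it is tangent to $S'$, then $|\partial_iF(x)|\lesssim s+d+a$, which is one more constraint on the derivatives of $F$. Either way, the contribution is $\lesssim sa$.

\emph{(iii) $|x-y|<a$ and $S=S'$.} We have $|\nabla_SF(y)|\lesssim d$. Since $x$ is not $\tau$-degenerate and $\rho a\ll\tau$, it follows that $|x-y|\lesssim d/\tau$. Therefore
\[
|G(x)|\lesssim s+d^2/\tau^2 .
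\]
We claim that $q'$ is at distance at least $d/2$ from the span of $q,\partial_1q,\partial_2q$. Suppose instead that $\|q'-\mu q-v\cdot\nabla q\|<d/2$ for some $\mu\in\R$ and $v\in\R^2$. As $\|q'-q\|\le Cd$, we get $|\mu-1|+|v|\le Cd$. Then
\[
\|q'-\mu\,q(\cdot+v/\mu)\|\le d/2+Cd^2<d,
\]
which contradicts the definition of $d$. So at any point, given $F$ and $\nabla F$ there, the standard deviation of $G$ is at least $\zeta d/2$. The net argument of Step 1 now bounds the contribution by $\lesssim s(s/d+d/\tau^2)$.

Altogether the probability is $\lesssim s(s/d+d^{1/40})$. Since $d^{1/40}\le s^{1/640}\le(s/d)^{1/640}$, the lemma follows.
\end{proof}

\end{document}
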